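\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\T}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bj}{\mathbf j}
\newcommand{\ep}{\varepsilon}
\makeatletter
\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}
\makeatother

\begin{document}

\title{Linear and Nonlinear Instability of Papaloizou--Pringle Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

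\begin{abstract}
We prove the Papaloizou--Pringle instability for the three-dimensional compressible Euler equations with a vacuum free boundary. For every adiabatic exponent $\gamma>1$, all sufficiently slender tori orbiting a point mass with angular velocity $r^{-q}$, $\sqrt3<q\le2$, have non-axisymmetric growing modes and are nonlinearly unstable.
\end{abstract}

\blfootnote{2020 \textit{Mathematics Subject Classification.} 35Q31, 35Q85, 35R35, 76E07, 76E30.}
\blfootnote{Keywords. Compressible Euler equations, Accretion tori, Papaloizou--Pringle instability, Physical vacuum, Weighted energy method, Hardy inequality.}

\section{Introduction}

A gas that orbits a compact object, and is too light to feel its own gravity, is commonly modelled by the compressible Euler equations in the field of a point mass:
\begin{equation}\label{Euler}
\begin{split}
\partial_t\rho+\dv(\rho\mathbf u)&=0,\\
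\rho(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)+\nabla P&=-\rho\nabla\Phi,\qquad \Phi(x)=-\frac1{|x|}.
\end{split}
\end{equation}
Here $x\in\mathbb R^3$, and $\rho,\mathbf u,P$ are the density, the velocity and the pressure. We take the polytropic law $P=K\rho^\gamma$ with $\gamma>1$ and write
\[
\alpha=\frac1{\gamma-1}.
\]
After rescaling the density we may assume $K=1/(\alpha+1)$, so that the enthalpy is $\rho^{1/\alpha}$.

Let $(r,\theta,z)$ be cylindrical coordinates. For $3/2<q\le2$ and $0<\ep^2<(2q-3)/(q-1)$, the system \eqref{Euler} has the steady solution $\rho=w_+^\alpha$, $\mathbf u=U$, where
\begin{equation}\label{torus}
U=r\Omega\,e_\theta,\qquad \Omega=r^{-q},\qquad
w=\frac1{|x|}-\frac{r^{2-2q}}{2q-2}-\frac{2q-3}{2q-2}+\frac{\ep^2}2 .
\end{equation}
The gas fills the solid torus $\T=\{w>0\}$, which shrinks to the circle $\{r=1,z=0\}$ as $\ep\to0$. These are the standard models of thick accretion discs. When $q=2$ the specific angular momentum is constant, and $q\to3/2$ is the Keplerian limit. The square of the epicyclic frequency is
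\[
\kappa^2=4\Omega^2+2r\Omega\Omega'=2(2-q)\Omega^2\ge0 .
\]
Thus Rayleigh's criterion holds, and no axisymmetric mode grows.

In 1984 Papaloizou and Pringle \cite{PP1} discovered that tori with $q=2$ are nevertheless unstable to global non-axisymmetric perturbations. In \cite{PP2} they found that the instability of slender tori extends to $q>\sqrt3$. Blaes \cite{Bl} computed the growth rate of slender polytropic tori with $q=2$. Goldreich, Goodman and Narayan \cite{GGN} described the unstable modes by height-integrated equations. These analyses rest on formal asymptotics and numerics. The nonlinear stage has been explored by simulation \cite{ZB,Haw}, in part because it is a possible source of gravitational waves \cite{KSMF}.

The mathematical theory of instability for a gas surrounded by vacuum begins with Jang \cite{J}, who proved that Lane--Emden stars with $6/5<\gamma<4/3$ are nonlinearly unstable. Lin and Wu \cite{LWu} recently treated further instability mechanisms and, conditionally, general equations of state. Both works concern radial motions of a body at rest. For rotating stars, Lin and Wang \cite{LW} gave linear stability criteria under axisymmetric perturbations. None of these results applies to \eqref{torus}. The unstable motion of a torus has no continuous symmetry, the equilibrium is sheared, and the growth rates are not given by a variational principle. The aim of this paper is to prove the Papaloizou--Pringle instability, first for the linearized equations and then for the full free boundary problem.

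The next section sets up Lagrangian coordinates adapted to the rotating flow and contains the statements of the results.

\section{Lagrangian formulation and main result}

\subsection{Physical vacuum}

The function $w$ is negative near the axis and near infinity. Its only critical points lie on the circle $\{r=1,z=0\}$, where $w=\ep^2/2$. Hence $\overline\T$ is compact and avoids the axis, $\partial\T$ is smooth, and
\begin{equation}\label{pv}
w=0,\quad\nabla w\ne0\quad\text{on }\partial\T .
\end{equation}
The squared sound speed is $w/\alpha$, so \eqref{pv} is the physical vacuum condition. The equations lose strict hyperbolicity at such a boundary. Local well-posedness for the Euler equations in this regime was obtained in \cite{CS,JM,IT}. We do not need these theorems, since our solutions are constructed directly.

\subsection{The equations in Lagrangian coordinates}

Following \cite{FR}, we describe the gas by its displacement $\xi(t,x)$, $x\in\overline\T$, from the steady flow. Put
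\[
\Psi=x+\xi,\qquad A=(\nabla\Psi)^{-1},\qquad J=\det\nabla\Psi,\qquad D=\partial_t+U\cdot\nabla=\partial_t+\Omega\,\partial_\theta,
\]
where $D$ acts on Cartesian components. On $\Psi(t,\T)$ define
\begin{equation}\label{Eul}
\mathbf u\circ\Psi=D\Psi=U+D\xi,\qquad \rho\circ\Psi=w^\alpha/J,
\end{equation}
and set $\rho=0$ elsewhere. Since $\dv U=0$ and $U\cdot\nabla w=0$, the continuity equation holds and the boundary moves with the gas. The momentum equation becomes
\begin{equation}\label{Lag}
E^i(\Psi):=D^2\Psi^i+A^k_i\partial_k(wJ^{-1/\alpha})+(\partial_i\Phi)(\Psi)=0,
\end{equation}
with repeated indices summed. The torus corresponds to $\xi=0$. By a \emph{classical solution} we mean a solution $\xi$ that is $C^3$ in $(t,x)$ up to the boundary, such that each $\Psi(t,\cdot)$ embeds $\overline\T$ in $\mathbb R^3\setminus\{0\}$. Its enthalpy is $wJ^{-1/\alpha}$, so it satisfies the physical vacuum condition.

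Introduce the weighted divergence
\[
\dv_\beta T=w^{-\beta}\partial_k(w^{\beta+1}T^k)=w\,\partial_kT^k+(\beta+1)\partial_kw\,T^k .
\]
By the Piola identity $\partial_k(JA^k_i)=0$, the pressure term in \eqref{Lag} equals $\frac1{\alpha+1}\dv_\alpha(A_iJ^{-1/\alpha})$. Write
\[
A^k_iJ^{-1/\alpha}=\delta^k_i-S^k_i(\nabla\xi)-Q^k_i(\nabla\xi),\qquad S^k_i(\nabla\xi)=\partial_i\xi^k+\tfrac1\alpha\delta^k_i\dv\xi .
\]
The function $Q$ is analytic near $0$ and vanishes there to second order. Then \eqref{Lag} reads
\begin{equation}\label{pert}
L\xi:=D^2\xi+\nabla^2\Phi\,\xi-\tfrac1{\alpha+1}\dv_\alpha S(\nabla\xi)=\tfrac1{\alpha+1}\dv_\alpha Q(\nabla\xi)+R(x,\xi),
\end{equation}
where $R(x,\xi)=\nabla\Phi(x)+\nabla^2\Phi(x)\xi-\nabla\Phi(x+\xi)$. Expanding $\dv_\alpha S$ gives a second expression for $L$:
\begin{equation}\label{LG}
L\xi=D^2\xi+\nabla^2(\Phi+w)\,\xi-\nabla G\xi,\qquad G\xi=\frac{\dv(w^\alpha\xi)}{\alpha w^{\alpha-1}}=\nabla w\cdot\xi+\frac w\alpha\dv\xi .
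\end{equation}

A complex tensor field $T$ has \emph{wave number} $m\in\mathbb Z$ if its components in the frame $(e_r,e_\theta,e_z)$ are $e^{im\theta}$ times functions of $(r,z)$. In that case
\begin{equation}\label{Dmode}
D(e^{st}T)=e^{st}(\sigma+\Omega\Lambda)T,\qquad \sigma=s+im\Omega(r),
\end{equation}
where the constant matrix $\Lambda$ generates rotations about $e_z$. On vectors, $\Lambda\xi=e_z\times\xi$. For $\xi$ of wave number $m$ we set $L_{s,m}\xi=e^{-st}L(e^{st}\xi)$. We call $(s,m)$ an \emph{unstable pair} if $\Real s>0$ and $L_{s,m}\xi=0$ for some nonzero $\xi\in C^\infty(\overline\T)$ of wave number $m$. The field $\xi$ is then a \emph{growing mode}.

\subsection{Main result}

We begin with the linearized problem.

\begin{theorem}\label{linear}
Let $\gamma>1$ and let $m\ge1$ be an integer.
\begin{enumerate}
\item If $\sqrt3<q\le2$, there is $\nu_*=\nu_*(\gamma,q)>0$ such that for all sufficiently small $\ep$ the torus \eqref{torus} has an unstable pair $(s,m)$ with
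\[
s=-im+m\ep\,(\nu_*+o(1))\qquad(\ep\to0).
\]
For $q=2$ one has $\nu_*=\sqrt{3(\gamma-1)/(2\gamma)}$.
\item If $3/2<q\le\sqrt3$ and $\mathcal K\subset\{\Real\nu>0\}$ is compact, then for all sufficiently small $\ep$ there is no unstable pair $(-im+m\ep\nu,m)$ with $\nu\in\mathcal K$.
\end{enumerate}
\end{theorem}

We measure nonlinear instability by the distance to all axisymmetric states. For a solution of \eqref{Euler} let
\[
\mathbf d(t)=\inf\big\{\|\rho(t)-\tilde\rho\|_{L^1(\mathbb R^3)}+\|\rho\mathbf u(t)-\tilde{\mathbf m}\|_{L^1(\mathbb R^3)}\big\}.
\]
The infimum runs over all pairs $(\tilde\rho,\tilde{\mathbf m})$ that are invariant under the rotations about some axis through the origin.

\begin{theorem}\label{main}
Let $\gamma>1$ and $\sqrt3<q\le2$. There is $\ep_0>0$ such that every torus \eqref{torus} with $0<\ep<\ep_0$ is nonlinearly unstable in the following sense. There are $\lambda,c_0,\delta_0>0$ such that, for each $k\ge3$ and all sufficiently small $\delta>0$, equation \eqref{Lag} has a classical solution $\xi^\delta$ on $[0,T^\delta]$, $T^\delta=\lambda^{-1}\ln(\delta_0/\delta)$, with
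\[
\|\xi^\delta(0)\|_{C^k(\overline\T)}+\|\partial_t\xi^\delta(0)\|_{C^k(\overline\T)}\le C_k\delta
\qquad\text{and}\qquad \mathbf d(T^\delta)\ge c_0 .
\]
\end{theorem}

A more precise version is Theorem \ref{precise}. It shows that the solutions $\xi^\delta$ are time translates of one solution, which tends to the torus as $t\to-\infty$.

\begin{remark}
The constant $c_0$ depends on neither $k$ nor $\delta$. By \eqref{Eul}, the initial domain, velocity and enthalpy are $O(\delta)$-close to those of the torus in $C^{k-1}$. At time $T^\delta$ the gas is at a fixed distance from every axisymmetric torus, whatever its tilt, mass or rotation law. The boundary has not yet formed any singularity.
\end{remark}

\begin{remark}
Slenderness is used only to produce a growing mode: Theorem \ref{precise} applies to every torus \eqref{torus} that has one. We do not decide which thick tori have growing modes. Part 2 of Theorem \ref{linear} shows that $\sqrt3$ is the exact threshold for the branch in part 1, but it does not exclude other instabilities for $q\le\sqrt3$.
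\end{remark}

To our knowledge, these are the first rigorous proofs of the Papaloizou--Pringle instability for the three-dimensional equations, at either the linear or the nonlinear level.

Our starting point is the method of \cite{J}. There the solution is launched along a growing mode that dominates its own nonlinear corrections. The corrections are controlled in spaces weighted by the equilibrium enthalpy, in which each normal derivative costs one more power of $w$, and Hardy inequalities close the estimates. These spaces go back to Jang and Masmoudi \cite{JM}, whose treatment of the curl we also use.

The argument of \cite{J} also needs a sharp bound on the linearized flow, which comes from self-adjointness and is not available here. We replace it by expanding the solution in the harmonics of one growing mode. For a harmonic of order $j$, the growth rate, the frequency and the wave number are all $O(j)$, and the growth rate is comparable to $j$. In this regime the weighted energy estimate loses no derivative, so the expansion converges. This is a degenerate form of ellipticity with a parameter \cite{AV}. Expansions in harmonics go back to Lyapunov and Poincar\'e. They were used for fluid instabilities by Grenier \cite{Gr}, and in convergent form by Grenier and Nguyen \cite{GN}; see also \cite{Bian} for a recent passage from linear to nonlinear instability for plasma columns. Our use of Cauchy's vorticity invariant in a recursion follows Zheligovsky and Frisch \cite{ZF}.

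Section \ref{S3} contains the linear theory and the proof of Theorem \ref{linear}. Section \ref{S4} collects the properties of the weighted spaces. The energy estimate is proved in Section \ref{S5}, and Theorem \ref{main} in Section \ref{S6}. We write $f\lesssim g$ for $f\le Cg$, and
\[
\|u\|_a^2=\int w^a|u|^2 .
\]
The integral is over $\T$ or over its cross-section $\Sigma$ in the $(r,z)$ half-plane, according to context. The corresponding space is $L^2_a$.

\section{The growing mode and linear instability}\label{S3}

\subsection{Reduction to a scalar equation}

Let $\Real s>0$. Since $\nabla(\Phi+w)=r\Omega^2e_r$, formulas \eqref{LG} and \eqref{Dmode} give, in the cylindrical frame,
\[
L_{s,m}\xi=M\xi-\nabla G\xi,\qquad
M=\begin{pmatrix}\sigma^2+\kappa^2-4\Omega^2&-2\Omega\sigma&0\\ 2\Omega\sigma&\sigma^2&0\\0&0&\sigma^2\end{pmatrix}.
\]
The determinant $\sigma^4(\sigma^2+\kappa^2)$ does not vanish, because $\Real\sigma>0$ and $\kappa$ is real. With $p=G\xi$, the equation $L_{s,m}\xi=F$ is therefore equivalent to
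\begin{equation}\label{scalar}
p-GM^{-1}\nabla p=f:=GM^{-1}F,\qquad \xi=M^{-1}(F+\nabla p).
\end{equation}

We identify a scalar of wave number $m$ with its profile on $\Sigma$. Let $V$ be the space of $p\in H^1_{\rm loc}(\Sigma)$ with $\|p\|_\alpha+\|\nabla p\|_\alpha<\infty$. Smooth functions on $\overline\Sigma$ are dense in $V$ \cite[Chapter 7]{Ku}, and $V$ embeds compactly in $L^2_{\alpha-1}$ by Lemma \ref{hardy} below. Multiply \eqref{scalar} by $\alpha w^{\alpha-1}\psi(r,z)e^{-im\theta}$ and integrate by parts. This gives the weak form
\begin{equation}\label{weak}
B_s(p,\psi)=\alpha\int_\Sigma w^{\alpha-1}f\psi\,r\,dr\,dz\qquad\text{for all }\psi\in V,
\end{equation}
where $B_s$ is the symmetric bilinear form
\begin{equation}\label{B}
B_s(p,\psi)=\int_\Sigma\Big\{\alpha w^{\alpha-1}p\psi+w^\alpha\Big[\frac{(p_r+gp)(\psi_r+g\psi)}{\sigma^2+\kappa^2}+\frac{p_z\psi_z+m^2r^{-2}p\psi}{\sigma^2}\Big]\Big\}\,r\,dr\,dz
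\end{equation}
and $g=2im\Omega/(r\sigma)$. The functions $1/\sigma$ and
$\sigma/(\sigma^2+\kappa^2)=\frac12\big(\frac1{\sigma+i\kappa}+\frac1{\sigma-i\kappa}\big)$ have positive real parts. Hence
\begin{equation}\label{garding}
\Real B_s(p,\sigma\bar p)\ge c\|\nabla p\|_\alpha^2-C\|p\|_{\alpha-1}^2 .
\end{equation}
By the Lax--Milgram lemma and compactness, $B_s:V\to V'$ is a Fredholm operator of index zero. It depends holomorphically on $s$.

\subsection{The behavior of solutions near the boundary}

\begin{lemma}\label{reg}
If $f\in C^\infty(\overline\Sigma)$ and $p\in V$ solves \eqref{weak}, then $p\in C^\infty(\overline\Sigma)$.
\end{lemma}

\begin{proof}
Interior regularity is standard. Near $\partial\Sigma$ use the coordinates $y=w\in[0,y_0]$ and $\tau\in\mathbb R/\mathbb Z$. After replacing $\psi$ by $\sigma\psi$, equation \eqref{weak} takes the form
\[
\iint\Big\{y^\alpha\big(a^{ij}\partial_jp\,\partial_i\psi+b^ip\,\partial_i\psi+c^j\partial_jp\,\psi\big)+y^{\alpha-1}(d\,p-f_1)\psi\Big\}\,dy\,d\tau=0
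\]
for $\psi$ supported in $\{y<y_0\}$. All coefficients are smooth up to $y=0$, and $\Real a^{ij}\zeta_j\bar\zeta_i\ge c|\zeta|^2$.

Translations in $\tau$ preserve the weights, so we may use difference quotients in $\tau$. The terms with weight $y^{\alpha-1}$ are absorbed by the inequality $\|v\|_{\alpha-1}\le\eta\|\nabla v\|_\alpha+C_\eta\|v\|_\alpha$, which follows from the compact embedding. We obtain that every $\partial_\tau^lp$ belongs to $V$ near the boundary.

Let $\mathcal F=a^{yj}\partial_jp+b^yp$. The equation says that $\partial_y(y^\alpha\mathcal F)=y^{\alpha-1}(g_0+yg_1)$. Here $g_0$ is a smooth function plus a combination of $p,\partial_\tau p,\partial_\tau^2p$, and $g_1$ is a combination of $\partial_yp,\partial_\tau\partial_yp$, all with smooth coefficients. Test functions need not vanish at $y=0$, so $y^\alpha\mathcal F$ vanishes there. Therefore
\begin{equation}\label{flux}
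\mathcal F=I_\alpha(g_0+yg_1)=I_\alpha g_0+yI_{\alpha+1}g_1,\qquad I_ag(y)=\int_0^1t^{a-1}g(ty)\,dt,
\end{equation}
and $\partial_yp=(\mathcal F-a^{y\tau}\partial_\tau p-b^yp)/a^{yy}$.

Say that a function is $O_\tau(y^{-\nu})$ if it and all its $\tau$-derivatives are $O(y^{-\nu})$. The Sobolev inequality in $\tau$ and the Cauchy--Schwarz inequality in $y$ show that $p$ and $\mathcal F$, and hence $\partial_yp$, are $O_\tau(y^{-\alpha/2})$. Suppose that $\partial_yp=O_\tau(y^{-\nu})$ with $0<\nu\le\alpha/2$, and put $\nu'=\max(\nu-\frac12,0)$. Then $p$, $g_0$ and $yg_1$ are $O_\tau(y^{-\nu'})$. Since $\nu'<\alpha$, formula \eqref{flux} gives $\partial_yp=O_\tau(y^{-\nu'})$. After finitely many steps $\partial_yp=O_\tau(1)$.

Let $\mathcal C^l$ be the class of functions whose derivatives $\partial_\tau^i\partial_y^{l'}$, with $i\ge0$ and $l'\le l$, are continuous up to $y=0$. We now have $p,g_0,yg_1\in\mathcal C^0$, so $\partial_yp\in\mathcal C^0$ by \eqref{flux}. If $\partial_yp\in\mathcal C^l$, then $p,g_0\in\mathcal C^{l+1}$ and $g_1\in\mathcal C^l$. The operators $I_a$ preserve these classes, and
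\[
\partial_y(yI_{\alpha+1}g_1)=g_1-\alpha I_{\alpha+1}g_1\in\mathcal C^l .
\]
Hence $\partial_yp\in\mathcal C^{l+1}$, and the lemma follows by induction.
\end{proof}

\begin{proposition}\label{fred}
Let $\Real s>0$ and $m\in\mathbb Z$.
\begin{enumerate}
\item The pair $(s,m)$ is unstable if and only if $B_s$ has a nontrivial kernel. Every growing mode satisfies $G\xi\not\equiv0$.
\item If $(s,m)$ is not unstable, then $L_{s,m}$ is a bijection on the vector fields in $C^\infty(\overline\T)$ of wave number $m$.
\item There is no unstable pair with $m=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first two statements follow from \eqref{scalar}, the Fredholm alternative and Lemma \ref{reg}. If $m=0$, then $\sigma=s$ and $g=0$, and \eqref{B} gives $\Real B_s(p,s\bar p)>0$ for $p\ne0$.
\end{proof}

\subsection{The existence of the growing mode}

We now prove Theorem \ref{linear}. Put $b=2q-3>0$. We first map $\Sigma$ to a fixed disc in a way that preserves vertical lines. Define $X=X(r)$, with the sign of $r-1$, and $Y=Y(r,z)$ by
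\[
\frac{\ep^2X^2}2=w(1,0)-w(r,0),\qquad \ep Y=z\Big(\frac2{r|x|(r+|x|)}\Big)^{1/2}.
\]
The second definition means that $\ep^2Y^2/2=1/r-1/|x|$. The functions $\ep X$ and $\ep Y$ do not depend on $\ep$. They are smooth coordinates near $(r,z)=(1,0)$, because $w_{rr}(1,0)=-b$. For small $\ep$ the cross-section becomes the unit disc $\mathbb D$, and
\[
w=\ep^2W,\qquad W=\tfrac12(1-X^2-Y^2).
\]
Moreover
\begin{gather*}
\fd:=\ep\partial_r=(\sqrt b+O(\ep))\partial_X+O(\ep)\partial_Y,\qquad \fd':=\ep\partial_z=(1+O(\ep))\partial_Y,\\
r\,dr\,dz=\ep^2\mathcal J\,dX\,dY,\qquad \mathcal J=b^{-1/2}+O(\ep).
\end{gather*}
Write $s=-im+m\ep\nu$, with $\nu$ in a compact subset of $\{\Real\nu>0\}$. Then $\sigma=m\ep\hat\sigma$, where
\[
\hat\sigma=\nu+i\,\frac{\Omega-1}\ep=\nu-\frac{iqX}{\sqrt b}+O(\ep).
\]
The function $\hat\sigma$ does not depend on $Y$. All error terms are uniform in $C^1(\overline{\mathbb D})$. In the rest of this section, $V$ and $\|\cdot\|_a$ refer to $\mathbb D$ and $W$.

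\medskip\noindent\textbf{The case $q=2$.}
Here $\kappa=0$, $b=1$ and $g=-\sigma_r/\sigma$. Substituting $p=\sigma\chi$ and $\psi=\sigma\varphi$ in \eqref{B}, we find that $\ep^{-2\alpha}B_s(p,\psi)$ equals
\begin{equation}\label{q2}
\int_{\mathbb D}\mathcal J\,W^\alpha(\fd\chi\,\fd\varphi+\fd'\chi\,\fd'\varphi)+m^2\ep^2\int_{\mathbb D}\mathcal J\big(r^{-2}W^\alpha+\alpha W^{\alpha-1}\hat\sigma^2\big)\chi\varphi .
\end{equation}
The first integral vanishes if $\chi$ or $\varphi$ is constant. By the compact embedding it is coercive, uniformly in $\ep$, on $V_\perp=\{\chi\in V:\int W^{\alpha-1}\chi=0\}$. So for small $\ep$ there is a unique $\chi\in1+V_\perp$ for which \eqref{q2} vanishes for all $\varphi\in V_\perp$. It is holomorphic in $\nu$, and $\|\chi-1\|_V=O(\ep^2)$. The remaining condition, with $\varphi=1$, is
\[
\int_{\mathbb D}W^\alpha+\alpha\int_{\mathbb D}W^{\alpha-1}(\nu-2iX)^2+O(\ep)=0 .
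\]
We have
\[
\alpha\int W^{\alpha-1}X^2=\int W^\alpha=\frac{\alpha}{2(\alpha+1)}\int W^{\alpha-1},
\]
so the condition reads $\nu^2-\frac3{2(\alpha+1)}+O(\ep)=0$. Rouch\'e's theorem gives a root $\nu=\nu_*+O(\ep)$, where $\nu_*^2=\frac3{2(\alpha+1)}=\frac{3(\gamma-1)}{2\gamma}$. Proposition \ref{fred} completes the proof for $q=2$.

\medskip\noindent\textbf{The case $q<2$.}
Put $\kappa_0^2=2(2-q)>0$ and $\hat g=2i\Omega/(r\hat\sigma)$. The form $B^\ep_\nu:=\ep^{-2\alpha}B_s$ is
\begin{equation}\label{Bep}
B^\ep_\nu(p,\psi)=\int_{\mathbb D}\mathcal J\Big\{\alpha W^{\alpha-1}p\psi+W^\alpha\Big[\frac{(\fd p+\hat gp)(\fd\psi+\hat g\psi)}{\kappa^2+m^2\ep^2\hat\sigma^2}+\frac{p\psi}{r^2\hat\sigma^2}+\frac{\fd'p\,\fd'\psi}{m^2\ep^2\hat\sigma^2}\Big]\Big\}.
\end{equation}
Since $\fd'\hat\sigma=0$, the argument for \eqref{garding} gives, uniformly for small $\ep$,
\begin{equation}\label{gardep}
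\Real B^\ep_\nu(p,\hat\sigma\bar p)\ge c\big(\|\partial_Xp\|_\alpha^2+\ep^{-2}\|\partial_Yp\|_\alpha^2\big)-C\|p\|_{\alpha-1}^2 .
\end{equation}
Let $V_0$ consist of the functions in $V$ that do not depend on $Y$. If $\psi\in V_0$, the last term of \eqref{Bep} vanishes and the others converge as $\ep\to0$. Denote the limit on $V_0\times V_0$ by $B^0_\nu$.

To compute it, set
\[
\varrho_0=\int W^\alpha\,dY=c_\alpha(1-X^2)^{\alpha+1/2},\qquad \varrho_1=\alpha\int W^{\alpha-1}\,dY,\qquad \eta=\frac{\sqrt b}q\,\nu .
\]
Then $\varrho_0'=-X\varrho_1$. At $\ep=0$ we have
\[
\sqrt b\,\hat g=-\frac{2b}q\,\frac1{X+i\eta},\qquad \hat g^2+\frac{\kappa_0^2}{\hat\sigma^2}=-\frac{2q}{\hat\sigma^2}=\sqrt b\,\hat g' .
\]
Thus $\kappa_0^2$ times the bracket in \eqref{Bep} tends to $bp'\psi'+\sqrt b\,(\hat gp\psi)'$. Integration by parts yields
\begin{equation}\label{B0}
\sqrt b\,\kappa_0^2\,B^0_\nu(p,\psi)=\int_{-1}^1\Big\{b\varrho_0\,p'\psi'+\varrho_1\Big(\kappa_0^2-\frac{2b}q\,\frac X{X+i\eta}\Big)p\psi\Big\}\,dX .
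\end{equation}
This is a long-wave form of the height-integrated problem of \cite{GGN}. It resembles Rayleigh's equation for a symmetric shear flow. As in that theory (compare \cite{Lin}), instability is detected from the neutral limit $\eta\to0$.

\begin{lemma}\label{limit}
Let $3/2<q<2$, and let $\mathcal Z$ be the set of $\nu$ with $\Real\nu>0$ for which $B^0_\nu$ has a nontrivial kernel. Then $\mathcal Z$ is discrete. It contains a real number $\nu_*>0$ if $q>\sqrt3$, and it is empty if $q\le\sqrt3$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the self-adjoint operator on $L^2(\varrho_1dX)$ defined by the form $b\int\varrho_0|p'|^2$ on $V_0$. Thus
\[
\mathcal Ap=-b\Big(\frac{1-X^2}{2\alpha+1}\,p''-Xp'\Big).
\]
Its eigenfunctions are the Gegenbauer polynomials, with eigenvalues $a_n=b\big(n+\frac{n(n-1)}{2\alpha+1}\big)$, $n\ge0$. Hence
\[
K_\eta=\frac{2b}q(\mathcal A+\kappa_0^2)^{-1}\frac X{X+i\eta}
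\]
is of trace class. The Fredholm determinant $d(\eta)=\det(I-K_\eta)$ is holomorphic in $\Real\eta>0$, and it vanishes exactly when $\nu\in\mathcal Z$. For these facts on determinants see \cite{Si}.

Let $\eta>0$. Then $K_\eta$ commutes with the antiunitary map $p\mapsto\overline{p(-X)}$, so $d(\eta)$ is real. The multiplier $X/(X+i\eta)$ is bounded by $1$. It tends almost everywhere to $0$ as $\eta\to\infty$ and to $1$ as $\eta\to0$. So $K_\eta$ converges in trace norm in both limits, and
\[
d(\infty)=1,\qquad d(0^+)=\prod_{n\ge0}\Big(1-\frac{2b/q}{a_n+\kappa_0^2}\Big).
\]
In particular $d\not\equiv0$, and $\mathcal Z$ is discrete. For $n\ge1$ we have
\[
a_n+\kappa_0^2\ge b+\kappa_0^2=1>4-\frac6q=\frac{2b}q,
\]
so these factors are positive. For $n=0$,
\begin{equation}\label{sqrt3}
\frac{2b}q-\kappa_0^2=\frac{2(q^2-3)}q .
\end{equation}
If $q>\sqrt3$, it follows that $d(0^+)<0$, and $d$ has a positive zero.

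Conversely, let $p\ne0$ lie in the kernel of $B^0_\nu$. Put $c=-i\eta$, which is not real, and $d\mu=\varrho_1|p|^2|X-c|^{-2}dX$. Taking $\psi=\bar p$ in \eqref{B0} gives
\[
b\int\varrho_0|p'|^2+\kappa_0^2\int|X-c|^2d\mu=\frac{2b}q\int X(X-\bar c)\,d\mu .
\]
The imaginary part shows that $\int X\,d\mu=0$. Hence
\[
\kappa_0^2\int(X^2+|c|^2)\,d\mu\le\frac{2b}q\int X^2d\mu .
\]
Therefore $\kappa_0^2<2b/q$, which by \eqref{sqrt3} means $q>\sqrt3$.
\end{proof}

We return to $\ep>0$. We use the following compactness property. Suppose that $\ep_n\to0$, that $\nu_n\to\nu$ with $\Real\nu>0$, and that $f_n\to f$ in $L^2_{\alpha-1}$. Suppose that $p_n\in V$ is bounded in $L^2_{\alpha-1}$ and satisfies
\[
B^{\ep_n}_{\nu_n}(p_n,\psi)=\int W^{\alpha-1}f_n\psi\qquad\text{for all }\psi\in V .
\]
By \eqref{gardep}, a subsequence converges weakly in $V$ and strongly in $L^2_{\alpha-1}$ to some $p\in V_0$. Passing to the limit, we get
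\begin{equation}\label{limeq}
B^0_\nu(p,\psi)=\int W^{\alpha-1}f\psi\qquad\text{for all }\psi\in V_0 .
\end{equation}

Let $\mathcal K\subset\{\Real\nu>0\}$ be compact and disjoint from $\mathcal Z$. Then for small $\ep$ and $\nu\in\mathcal K$ the form $B^\ep_\nu$ is invertible, and the solution operator $\mathcal R_\ep(\nu):f\mapsto p$ is uniformly bounded on $L^2_{\alpha-1}$. Otherwise, by the Fredholm alternative, there would be sequences as above with $\|p_n\|_{\alpha-1}=1$ and $f_n\to0$, and \eqref{limeq} would give a point of $\mathcal K\cap\mathcal Z$. Together with Lemma \ref{limit}, this proves part 2 of Theorem \ref{linear}.

Now let $\sqrt3<q<2$, and let $p_*\ne0$ lie in the kernel of $B^0_{\nu_*}$. Take any small closed disc around $\nu_*$ that contains no other point of $\mathcal Z$. Suppose that, along a sequence $\ep\to0$, the form $B^\ep_\nu$ is invertible on the whole disc. Then $\mathcal R_\ep$ is holomorphic on the disc and uniformly bounded on its boundary. By the maximum principle, $\mathcal R_\ep(\nu_*)\bar p_*$ is bounded. So \eqref{limeq} has a solution $p$ with $\nu=\nu_*$ and $f=\bar p_*$. The choice $\psi=p_*$ and the symmetry of $B^0_{\nu_*}$ give $\|p_*\|_{\alpha-1}=0$, a contradiction.

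Thus, for all small $\ep$, the form $B^\ep_\nu$ has a nontrivial kernel at some $\nu$ in the disc. The disc is arbitrarily small, so part 1 follows from Proposition \ref{fred}. \qed

\section{The weighted energy spaces}\label{S4}

From now on $\ep$ is fixed and need not be small. Constants may depend on the torus.

\subsection{Hardy inequalities}

The following lemma holds on $\T$, on $\Sigma$, and on $\mathbb D$ with the weight $W$.

\begin{lemma}\label{hardy}
For $a>-1$, integers $l\ge0$ and $u$ smooth up to the boundary,
\begin{equation}\label{H}
\|u\|_a\lesssim\sum_{i\le l}\|\nabla^iu\|_{a+2l}.
\end{equation}
Moreover, $V$ embeds compactly in $L^2_{\alpha-1}$.
\end{lemma}

\begin{proof}
From $\int\dv(w^{a+1}|u|^2\nabla w)=0$ we get
\[
(a+1)\int w^a|\nabla w|^2|u|^2\lesssim\|u\|_a\big(\|u\|_{a+2}+\|\nabla u\|_{a+2}\big).
\]
Since $|\nabla w|^2+w^2\ge c>0$, this proves \eqref{H} for $l=1$. The general case follows by iteration.

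Let $\varsigma=\frac12\min(\alpha,1)$. By \eqref{H} and density, $V\subset L^2_{\alpha-1-\varsigma}$. Hence $\int_{w<\eta}w^{\alpha-1}|u|^2\lesssim\eta^\varsigma\|u\|_V^2$. Rellich's theorem in the interior now gives compactness.
\end{proof}

The vector fields
\[
Z_{lk}=\partial_lw\,\partial_k-\partial_kw\,\partial_l
\]
annihilate $w$. A \emph{word} $\Gamma$ is a product, in any order, of factors $\partial_l$ and $Z_{lk}$. We write $|\Gamma|$ for the number of factors and $[\Gamma]$ for the number of factors of the form $\partial_l$. Following \cite{JM,J}, we define
\[
\|u\|_{n,a}=\sum_{|\Gamma|\le n}\|\Gamma u\|_{a+[\Gamma]},\qquad \|u\|_{\cX^n}=\|u\|_{n,\alpha},\qquad \|u\|_{\cY^n}=\|u\|_{n,\alpha+1}.
\]
The norms of tensors are those of their Cartesian components. By the Leibniz rule, $\|fu\|_{n,a}\lesssim\|f\|_{C^n}\|u\|_{n,a}$.

\subsection{$L^\infty$ bounds}

\begin{lemma}\label{algebra}
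Let $a\ge0$ and $u,v\in C^\infty(\overline\T)$.
\begin{enumerate}
\item If $n\ge\lceil a\rceil+2k+4$, then $\|u\|_{C^k}\lesssim\|u\|_{n,a}$.
\item If $n\ge2(\lceil a\rceil+6)$, then $\|uv\|_{n,a}\lesssim\|u\|_{n,a}\|v\|_{n,a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Combine the embedding $H^2\subset L^\infty$ with \eqref{H} for $l=\lceil a\rceil+k+2$. This gives
\begin{equation}\label{sup1}
\sup|u|\lesssim\sum_{i\le\lceil a\rceil+k+4}\|\nabla^iu\|_{a+k+i}.
\end{equation}
Applied to the derivatives of $u$ of order at most $k$, it proves part 1.

Next we claim that for every integer $k\ge0$,
\begin{equation}\label{sup2}
\sup w^{k/2}|u|\lesssim\sum_{i\le\lceil a\rceil+6}\|\nabla^iu\|_{a+k+i}.
\end{equation}
For $k\le2$ this follows from \eqref{sup1}. For $k\ge3$, use the Sobolev inequality on the ball of radius $cw(x)$ around $x$, on which $w$ is comparable to $w(x)$. It gives
\[
w(x)^{k/2}|u(x)|\lesssim\sum_{i\le2}\|\nabla^iu\|_{k+2i-3}.
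\]
Then \eqref{H} with $l=\lceil a\rceil+3$ yields \eqref{sup2}.

Finally, $\Gamma(uv)$ is a sum of terms $\Gamma'u\,\Gamma''v$ with $|\Gamma'|+|\Gamma''|=|\Gamma|$ and $[\Gamma']+[\Gamma'']=[\Gamma]$. By symmetry we may assume $|\Gamma'|\le n/2$. Then $w^{[\Gamma']/2}|\Gamma'u|\lesssim\|u\|_{n,a}$ by \eqref{sup2}, and part 2 follows.
\end{proof}

\subsection{Commutators}

The next lemma expresses the shift of weights on which the method rests: each factor $\partial_l$ turns $\dv_\beta$ into $\dv_{\beta+1}$.

\begin{lemma}\label{comm}
Let $|\Gamma|\le n$ and $\beta=\alpha+[\Gamma]$. For smooth $u$ and $T$,
\begin{align}
\|\Gamma\nabla u-\nabla\Gamma u\|_{\beta+1}&\lesssim\|\nabla u\|_{\cY^{n-1}},\label{c1}\\
\|\Gamma\dv_\alpha T-\dv_\beta\Gamma T\|_\beta&\lesssim\|T\|_{\cY^n}.\label{c2}
\end{align}
Norms of order $-1$ are understood to be zero.
\end{lemma}

\begin{proof}
Below, $h$ denotes functions that are smooth on $\overline\T$. The commutator $[Z,\partial_k]$ is a combination of the $\partial_l$. By induction, $\Gamma\nabla u-\nabla\Gamma u$ is a sum of terms $h\,\Gamma'\nabla u$ with $|\Gamma'|<|\Gamma|$ and $[\Gamma']\le[\Gamma]$. This gives \eqref{c1}.

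For any $\beta$ and any $Z=Z_{ij}$ we have the identities
\begin{align*}
\partial_l\dv_\beta T&=\dv_{\beta+1}\partial_lT+Z_{lk}T^k+(\beta+1)(\partial_l\partial_kw)T^k,\\
Z\dv_\beta T&=\dv_\beta ZT+w[Z,\partial_k]T^k+(\beta+1)(Z\partial_kw)T^k .
\end{align*}
By induction on $|\Gamma|$, they show that $\Gamma\dv_\alpha T-\dv_{\alpha+[\Gamma]}\Gamma T$ is a sum of terms of three types:
\begin{itemize}
\item[(i)] $h\,\Gamma'T$ with $|\Gamma'|\le|\Gamma|$ and $[\Gamma']\le[\Gamma]-1$;
\item[(ii)] $h\,\Gamma'T$ with $|\Gamma'|\le|\Gamma|-1$ and $[\Gamma']\le[\Gamma]$;
\item[(iii)] $wh\,\Gamma'T$ with $|\Gamma'|\le|\Gamma|$ and $[\Gamma']\le[\Gamma]+1$.
\end{itemize}
Indeed, one more factor $Z$ preserves each type, since $Zw=0$. One more factor $\partial_l$ preserves each type unless it falls on the $w$ in (iii), in which case it produces type (ii).

Terms (i) and (iii) are bounded in $L^2_\beta$ by $\|T\|_{\cY^n}$ directly from the definition. For (ii), inequality \eqref{H} gives
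\[
\|\Gamma'T\|_\beta\lesssim\|\nabla\Gamma'T\|_{\beta+2}+\|\Gamma'T\|_{\beta+2}\lesssim\|T\|_{\cY^n}.\qedhere
\]
\end{proof}

\section{Weighted energy estimates}\label{S5}

The pressure term does not control $\curl\xi$, so we first record the conservation of vorticity. For a smooth map $\Psi=x+\xi$ near the identity put
\begin{equation}\label{omega}
\omega=\nabla D\Psi^i\times\nabla\Psi^i=\curl U+\cV\xi+\nabla D\xi^i\times\nabla\xi^i,\qquad \cV\xi:=\curl D\xi+\nabla U^i\times\nabla\xi^i .
\end{equation}
The vector field $\omega$ corresponds to the two-form $dD\Psi^i\wedge d\Psi^i$. Applying $\partial_t+\mathcal L_U$ to this form gives $dD^2\Psi^i\wedge d\Psi^i$. By \eqref{Lag},
\[
D^2\Psi^i\,d\Psi^i=E^i\,d\Psi^i-d\big(wJ^{-1/\alpha}+\Phi(\Psi)\big).
\]
Since $\dv U=0$, we conclude that
\begin{equation}\label{cauchy}
D\omega-\omega\cdot\nabla U=\curl\big(E^i(\Psi)\nabla\Psi^i\big).
\end{equation}

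On a field $e^{st}\omega$ of wave number $m$, the left side of \eqref{cauchy} acts as
\begin{equation}\label{transport}
\omega\mapsto\sigma\omega-r\Omega'\,(\omega\cdot e_r)\,e_\theta .
\end{equation}
This map is injective when $\Real s>0$. Write $\cV_{s,m}\xi=e^{-st}\cV(e^{st}\xi)$. Linearizing \eqref{cauchy} at $\xi=0$, we see that
\begin{equation}\label{linvort}
\cV_{s,m}\xi=0\qquad\text{for every growing mode }\xi .
\end{equation}
Also, commuting $\curl$ with $D$ and using \eqref{Dmode}, we have
\begin{equation}\label{Vform}
\cV_{s,m}\xi=\sigma\curl\xi+\mathfrak B(x)\nabla\xi,
\end{equation}
where $\mathfrak B$ is smooth and does not depend on $(s,m)$.

\begin{proposition}\label{energy}
Let $n\ge0$ and $A_0\ge1$. There are $\mu_0\ge1$ and $C$ with the following property. Suppose that
\[
\mu:=\Real s\ge\mu_0,\qquad |s|+|m|\le A_0\mu .
\]
Let $\xi\in C^\infty(\overline\T)$ have wave number $m$ and satisfy
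\[
L_{s,m}\xi=\tfrac1{\alpha+1}\dv_\alpha Q+R,\qquad \cV_{s,m}\xi=\Upsilon
\]
for some smooth fields $Q,R,\Upsilon$. Then
\begin{equation}\label{est}
\mu\|\xi\|_{\cX^n}+\|\nabla\xi\|_{\cY^n}\le C\big(\|Q\|_{\cY^n}+\mu^{-1}\|R\|_{\cX^n}+\mu^{-1}\|\Upsilon\|_{\cY^n}\big).
\end{equation}
\end{proposition}

\begin{proof}
Denote the left side of \eqref{est} by $\cE_n$, with $\cE_{-1}=0$, and the bracket on the right by $\mathcal N$. By induction on $n$, it suffices to prove $\cE_n\lesssim\cE_{n-1}+\mathcal N$ for large $\mu$. The hypothesis on $(s,m)$ gives
\[
\Real\sigma=\mu,\qquad \|\sigma\|_{C^{n+1}}\lesssim\mu,\qquad\|\sigma^{-1}\|_{C^n}\lesssim\mu^{-1}.
\]
Hence \eqref{Vform} implies
\begin{equation}\label{curlest}
\|\curl\xi\|_{\cY^n}\lesssim\mu^{-1}\cE_n+\mathcal N .
\end{equation}

By \eqref{pert} and \eqref{Dmode}, the equation for $\xi$ is
\[
\sigma^2\xi-\tfrac1{\alpha+1}\dv_\alpha\big(S(\nabla\xi)+Q\big)=R-(2\sigma\Omega\Lambda+\Omega^2\Lambda^2+\nabla^2\Phi)\xi .
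\]
Apply a word $\Gamma$ with $|\Gamma|\le n$, and put $\eta=\Gamma\xi$ and $\beta=\alpha+[\Gamma]$. We have $\|[\Gamma,\sigma^2]\xi\|_\beta\lesssim\mu^2\|\xi\|_{\cX^{n-1}}\le\mu\cE_{n-1}$. Together with Lemma \ref{comm}, this gives
\begin{equation}\label{eta}
\sigma^2\eta-\tfrac1{\alpha+1}\dv_\beta\big(S(\nabla\eta)+T'\big)=F',
\end{equation}
where
\[
\|T'\|_{\beta+1}\lesssim\cE_{n-1}+\mathcal N,\qquad \|F'\|_\beta\lesssim\cE_n+\mu\,(\cE_{n-1}+\mathcal N).
\]

Multiply \eqref{eta} by $w^\beta\bar\sigma\bar\eta$, integrate by parts, and take real parts. There is no boundary term, since $w^{\beta+1}$ vanishes on $\partial\T$. We use $\Real(\sigma^2\bar\sigma)=\mu|\sigma|^2\ge\mu^3$, and the fact that
\[
S^k_i(\nabla\eta)\,\partial_k\bar\eta^i=|\nabla\eta|^2-|\curl\eta|^2+\tfrac1\alpha|\dv\eta|^2
\]
is real. The terms in which a derivative falls on $\bar\sigma$ are bounded by $C\mu(\|\nabla\eta\|_{\beta+1}+\|T'\|_{\beta+1})\|\eta\|_\beta$. After division by $\mu$ we obtain
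\begin{align*}
\mu^2\|\eta\|_\beta^2+\|\nabla\eta\|_{\beta+1}^2\lesssim{}&\|\curl\eta\|_{\beta+1}^2+\big(\|F'\|_\beta+\|\nabla\eta\|_{\beta+1}\big)\|\eta\|_\beta\\
&+\|T'\|_{\beta+1}\big(\|\nabla\eta\|_{\beta+1}+\|\eta\|_\beta\big).
\end{align*}

Put $\mathcal M=\mu^{-1}\cE_n+\cE_{n-1}+\mathcal N$. By \eqref{c1} and \eqref{curlest},
\[
\|\curl\eta\|_{\beta+1}\lesssim\mathcal M,\qquad \|\nabla\eta\|_{\beta+1}\lesssim\cE_n,\qquad \|\eta\|_\beta\le\mu^{-1}\cE_n .
\]
So the right side above is at most $C(\mathcal M^2+\mathcal M\cE_n)$. Sum over $\Gamma$, and use \eqref{c1} once more to pass from $\nabla\Gamma\xi$ to $\Gamma\nabla\xi$. The result is $\cE_n^2\lesssim\mathcal M^2+\mathcal M\cE_n$, and hence $\cE_n\lesssim\mathcal M$. For large $\mu$ the term $\mu^{-1}\cE_n$ is absorbed.
\end{proof}

\section{Nonlinear instability}\label{S6}

For an unstable pair $(s,m)$ and $\bj=(j_1,j_2)\in\mathbb N_0^2$, define the harmonics
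\[
s_\bj=j_1s+j_2\bar s,\qquad m_\bj=(j_1-j_2)m,\qquad |\bj|=j_1+j_2 .
\]
They satisfy
\begin{equation}\label{sector}
\Real s_\bj=|\bj|\Real s,\qquad |s_\bj|+|m_\bj|\le A_0\Real s_\bj,\qquad A_0=\frac{|s|+|m|}{\Real s}.
\end{equation}
The role of the largest growing mode in \cite{J} is played here by a mode that has no unstable higher harmonic.

\begin{lemma}\label{nonres}
If $(s',m')$ is an unstable pair, there is an unstable pair $(s,m)$ with $\Real s\ge\Real s'$ and $m\ne0$ such that no $(s_\bj,m_\bj)$ with $|\bj|\ge2$ is unstable.
\end{lemma}

\begin{proof}
By \eqref{sector}, \eqref{linvort} and Proposition \ref{energy} with zero data, only finitely many harmonics of $(s',m')$ are unstable. Let $(s,m)$ be one of the largest order. Its harmonics of order at least $2$ are harmonics of $(s',m')$ of strictly larger order, so they are not unstable. Finally, $m\ne0$ by Proposition \ref{fred}.
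\end{proof}

\begin{theorem}\label{precise}
Let $\gamma>1$ and $3/2<q\le2$. Suppose that a torus \eqref{torus}, of any thickness, has an unstable pair. Let $(s,m)$ be given by Lemma \ref{nonres}, let $\xi_0$ be a corresponding growing mode, and put $\lambda=\Real s$. Then there are times $T_3\ge T_4\ge\cdots$ and a real classical solution $\xi$ of \eqref{Lag} on $(-\infty,T_3]$ such that, for every $k\ge3$,
\begin{equation}\label{asym}
\sum_{l\le3}\big\|\partial_t^l\big(\xi(t)-2\Real(e^{st}\xi_0)\big)\big\|_{C^k(\overline\T)}\le C_ke^{2\lambda t}\qquad\text{for }t\le T_k .
\end{equation}
Moreover, there is $c>0$ such that
\begin{equation}\label{lower}
\mathbf d(t)\ge ce^{\lambda t}\qquad\text{for }t\le T_3 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: the formal solution.} We seek
\[
\xi=\sum_{|\bj|\ge1}\zeta_1^{j_1}\zeta_2^{j_2}\,\xi_\bj,\qquad \xi_{(1,0)}=\xi_0,\quad\xi_{(0,1)}=\bar\xi_0,
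\]
where $\xi_\bj$ is smooth and has wave number $m_\bj$. We regard $\zeta_1,\zeta_2$ as indeterminates, on which $\partial_t$ acts as $s\zeta_1\partial_{\zeta_1}+\bar s\zeta_2\partial_{\zeta_2}$. Let $Q_\bj$ and $R_\bj$ be the coefficients of $Q(\nabla\xi)$ and $R(x,\xi)$. They involve only coefficients of $\xi$ of order less than $|\bj|$. They have wave number $m_\bj$, because \eqref{pert} is invariant under rotations about $e_z$. Equation \eqref{pert} becomes
\begin{equation}\label{rec}
L_{s_\bj,m_\bj}\xi_\bj=\tfrac1{\alpha+1}\dv_\alpha Q_\bj+R_\bj,\qquad|\bj|\ge2 .
\end{equation}
By Lemma \ref{nonres} and Proposition \ref{fred}, these equations determine all the $\xi_\bj\in C^\infty(\overline\T)$ uniquely. Uniqueness gives $\xi_{(j_2,j_1)}=\overline{\xi_{(j_1,j_2)}}$.

The derivation of \eqref{cauchy} uses only the product and chain rules, so it applies to formal series. For our series the right side vanishes. Since \eqref{transport} is injective, every coefficient of $\omega$ of positive order vanishes. By \eqref{omega},
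\begin{equation}\label{recvort}
\cV_{s_\bj,m_\bj}\xi_\bj=\Upsilon_\bj:=-\sum_{\bj'+\bj''=\bj}\nabla\big((s_{\bj'}+U\cdot\nabla)\xi^i_{\bj'}\big)\times\nabla\xi^i_{\bj''}.
\end{equation}

\emph{Step 2: convergence.} Fix $k\ge3$. Choose $N$ so large that Lemma \ref{algebra} gives the product estimate in both $\cX^N$ and $\cY^N$, as well as $\|u\|_{C^k}\lesssim\|u\|_{\cX^N}$. Put
\[
e_\bj=\|\xi_\bj\|_{\cX^N}+\|\nabla\xi_\bj\|_{\cY^N},\qquad \Pi^l_\bj=\sum_{\bj_1+\dots+\bj_l=\bj}e_{\bj_1}\cdots e_{\bj_l}.
\]
The function $Q$ is analytic near $0$, and $\Phi$ is analytic near $\overline\T$. By Cauchy's estimates, the Taylor coefficients of order $l$ of $Q$, and those of $R(x,\cdot)$ measured in $C^N(\overline\T)$, are bounded by $C^l$. Therefore
\[
\|Q_\bj\|_{\cY^N}+\|R_\bj\|_{\cX^N}\le\sum_{l\ge2}C^l\,\Pi^l_\bj .
\]
We have $\partial_lD\xi=D\partial_l\xi+\partial_lU\cdot\nabla\xi$, and $\nabla\xi_{\bj'}$ has wave number $m_{\bj'}$. So \eqref{Dmode} gives
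\[
\big\|\nabla\big((s_{\bj'}+U\cdot\nabla)\xi_{\bj'}\big)\big\|_{\cY^N}\lesssim|\bj'|\,e_{\bj'},\qquad\text{and hence}\qquad \|\Upsilon_\bj\|_{\cY^N}\lesssim|\bj|\,\Pi^2_\bj .
\]

Apply Proposition \ref{energy} to \eqref{rec} and \eqref{recvort}, with $\mu=\lambda|\bj|$. The factor $\mu^{-1}$ in \eqref{est} cancels the factor $|\bj|$ in the bound for $\Upsilon_\bj$. So there are $n_0\ge1$ and $C_1\ge1$ such that
\begin{equation}\label{major}
e_\bj\le\sum_{l\ge2}C_1^l\,\Pi^l_\bj\qquad\text{for }|\bj|>n_0 .
\end{equation}
For $a>0$ let $f_n=\sum_{1\le|\bj|\le n}e_\bj a^{|\bj|}$. Then \eqref{major} implies
\[
f_n\le f_{n_0}+\sum_{l\ge2}(C_1f_{n-1})^l\qquad\text{for }n>n_0 .
\]
Choose $a$ so small that $f_{n_0}\le1/(8C_1^2)$. If $f_{n-1}\le2f_{n_0}$, the sum on the right is at most $8C_1^2f_{n_0}^2\le f_{n_0}$. By induction, $f_n\le2f_{n_0}$ for all $n$.

Now substitute $\zeta_1=e^{st}$ and $\zeta_2=e^{\bar st}$. When $e^{\lambda t}\le a/2$, the series
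\[
\xi(t)=\sum_{|\bj|\ge1}e^{s_\bj t}\xi_\bj
\]
and its time derivatives converge absolutely in $C^k(\overline\T)$. The sum is real, does not depend on $k$, and satisfies \eqref{asym} for a suitable $T_k$. Decreasing $T_3$, we make $\sum e^{\lambda|\bj|t}\|\xi_\bj\|_{C^2}$ as small as we wish for $t\le T_3$. Then the Taylor series of $Q$ and $R$ may be rearranged, so $\xi$ solves \eqref{pert}. Also, $\Psi(t,\cdot)$ is an embedding that avoids the origin.

\emph{Step 3: loss of axial symmetry.} Let $p_0=G\xi_0$, which is nonzero by Proposition \ref{fred}. Choose an axisymmetric cutoff $\chi\in C_c^\infty(\T)$ with $\chi\ge0$ and $\chi p_0\not\equiv0$. The function $\phi=\chi\bar p_0\in C_c^\infty(\mathbb R^3)$ has wave number $-m\ne0$. By \eqref{Eul}, Taylor's formula and \eqref{asym},
\begin{align*}
\int\rho(t)\,\phi\,dx=\int_\T w^\alpha\phi(x+\xi)\,dx&=\int_\T w^\alpha\nabla\phi\cdot\big(e^{st}\xi_0+e^{\bar st}\bar\xi_0\big)\,dx+O(e^{2\lambda t})\\
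&=-\alpha e^{st}\int_\T w^{\alpha-1}\chi|p_0|^2\,dx+O(e^{2\lambda t}).
\end{align*}
Here we used that functions of nonzero wave number have zero integral. After decreasing $T_3$ again,
\begin{equation}\label{moment}
\Big|\int\rho(t)\,\phi\,dx\Big|\ge c'e^{\lambda t}\qquad\text{for }t\le T_3 .
\end{equation}

Let $(\tilde\rho,\tilde{\mathbf m})$ be invariant under the rotations about an axis $\mathbb R\mathbf n$, $|\mathbf n|=1$. Let $d$ be its $L^1$ distance from $(\rho,\rho\mathbf u)(t)$. We may assume $d\le1$.

The force is central and the pressure vanishes on the boundary, so $\int x\times\rho\mathbf u\,dx$ is conserved. Letting $t\to-\infty$, we see that it equals $\ell_0e_z$, where $\ell_0=\int_\T w^\alpha r^2\Omega\,dx>0$. Fix a ball centered at the origin that contains $\T$ and contains the gas for all $t\le T_3$. The integral of $x\times\tilde{\mathbf m}$ over this ball is parallel to $\mathbf n$, and it differs from $\ell_0e_z$ by $O(d)$. Hence there is a rotation $\mathcal O$ with $\mathcal Oe_z=\pm\mathbf n$ and $|\mathcal O-I|\lesssim d$.

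Since $\tilde\rho\circ\mathcal O$ is symmetric about $e_z$, we have $\int\tilde\rho\;\phi\circ\mathcal O^{-1}=0$. Therefore
\[
\Big|\int\rho\,\phi\Big|\le\Big|\int(\rho-\tilde\rho)\,\phi\Big|+\Big|\int\tilde\rho\,(\phi-\phi\circ\mathcal O^{-1})\Big|\lesssim d .
\]
With \eqref{moment}, this proves \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{linear} with $m=1$, there is $\ep_0>0$ such that every torus with $\ep<\ep_0$ has an unstable pair. Let $\xi$ be the solution from Theorem \ref{precise}, and put $\delta_0=e^{\lambda T_3}$ and $c_0=c\delta_0$. For $0<\delta<e^{\lambda T_k}$ set
\[
\xi^\delta(t)=\xi\big(t+\lambda^{-1}\ln\delta\big).
\]
Equation \eqref{Lag} is autonomous, so $\xi^\delta$ is a classical solution on $[0,T^\delta]$. By \eqref{asym}, its data are $O(\delta)$ in $C^k$. By \eqref{lower}, it satisfies $\mathbf d(T^\delta)\ge c_0$.
\end{proof}

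\end{document}
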